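\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{conn}{Connectedness Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lri}{\mathfrak{O}}
\newcommand{\gri}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rad}{Rad}
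\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title[Local abscissae of zeta functions of groups]{On local abscissae
of zeta functions of groups\\ and a local form of the
Larsen--Lubotzky conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler factors of zeta functions of groups vary with the prime like
the numbers of points on algebraic varieties. We prove that, outside a
finite set of primes, their abscissae of convergence do not vary at
all. The compact $p$-adic analytic groups attached to a perfect Lie
algebra over a number field have the same degree of representation
growth at almost all places and over all finite extensions, and this
degree is given by a log canonical threshold. In particular, for an
unramified semisimple group over a $p$-adic field with $p$ large, it
depends only on the absolute root system. We prove the same uniformity
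for representations of nilpotent groups and for subgroup, normal
subgroup, subring and submodule growth.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

For a group $G$ let $r_n(G)$ be the number of isomorphism classes of
irreducible complex representations of dimension $n$, continuous ones
if $G$ is profinite. When these numbers are finite, they are the
coefficients of the \emph{representation zeta function}
\[
\zeta_G(s)=\sum_{n=1}^\infty r_n(G)\,n^{-s}.
\]
Its \emph{abscissa of convergence} $\alpha(G)$ is the degree of
polynomial growth of $\sum_{n\le N}r_n(G)$, and is unchanged on passing
to a subgroup of finite index \cite{LM,LL}.

Larsen and Lubotzky \cite[Conjecture~1.5]{LL} conjectured that all
irreducible lattices in a given semisimple group of higher rank have
the same abscissa. Avni, Klopsch, Onn and Voll proved this for
arithmetic groups in characteristic $0$ with the Congruence Subgroup
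Property, first in type $A_2$ \cite{AKOV10,AKOV13} and then in general
\cite{AKOV16}: the abscissa depends only on the absolute root system.

The zeta function of such a group is essentially an Euler product,
whose non-archimedean factors are the zeta functions of compact
$p$-adic groups such as $\SL_n(\Z_p)$. Less is known about how the
abscissae of these factors vary. They take finitely many values and do
not decrease under extension of the valuation ring
\cite[Theorem~B]{AKOV13}, and the largest value occurs at infinitely
many primes \cite[Section~2]{AKOV16}. Explicit formulae show that they
are constant in some small cases, notably in types $A_1$ and $A_2$
\cite{Ja,AKOV13}. In general there is an obstruction. Each candidate
pole is attached to a divisor in a resolution of singularities, and it
can be a pole only if that divisor has a $p$-adic point. A divisor which
is not geometrically irreducible has no smooth $p$-adic point for a set
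of primes of positive density. For this reason the results just quoted
do not decide whether $\alpha(\SL_n(\Z_p))$ is independent of $p$, even
for large $p$.

The purpose of this paper is to show that the obstruction never affects
the rightmost pole. We state the results in this section and prove them
in Section~\ref{sec:method}.

\smallskip

Let $k\subset\C$ be a number field with ring of integers $\gri$. The
letter $F$ denotes a finite extension of the completion $k_v$ at a
non-archimedean place $v$, and $\Lri$ denotes its valuation ring. A
statement holds \emph{for almost all $F$} if there is a finite set $S$
of places such that it holds for \emph{all} finite extensions $F$ of
\emph{all} $k_v$ with $v\notin S$.

Let $\fg$ be a Lie algebra of dimension $d$ over $k$. For $j\ge1$ let
$\fp_j\subseteq k[\fg^*]$ be the ideal generated by the Pfaffians of
size $2j$ of the alternating form $(x,y)\mapsto\omega([x,y])$, regarded
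as polynomials of degree $j$ in $\omega\in\fg^*$. These ideals do not
depend on the choice of a basis. Let $M$ be a common multiple of the
numbers $2j-1$ with $1\le j\le d/2$, and put
\begin{equation}\label{eq:beta}
\fa(\fg)=\sum_{1\le j\le d/2}\fp_j^{\,M/(2j-1)},\qquad
\beta(\fg)=2d-2-M\cdot\lct\bigl(\fa(\fg)\bigr).
\end{equation}
Here $\lct$ is the \emph{log canonical threshold} at the origin: for an
ideal with generators $f_1,\dots,f_l$, it is the supremum of all $c$
such that $(\sum_i|f_i|^2)^{-c}$ is integrable near $0\in\C^d$. The
number $\beta(\fg)$ is rational and depends only on $\C\otimes_k\fg$.

\begin{thmABC}\label{thm:perfect}
Let $\fg\ne0$ be a perfect Lie algebra over $k$, and let $G$ be a
compact $p$-adic analytic group with Lie algebra $F\otimes_k\fg$. Then
$\alpha(G)\le\beta(\fg)$, and for almost all $F$ one has
\[
\alpha(G)=\beta(\fg).
\]
\end{thmABC}

This applies to all the groups $\mathsf{G}^m(\Lri)$ of \cite{AKOV10}.
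Outside a finite set of places, the inequality
$\alpha(\mathsf{G}^m(\Lri_1))\le\alpha(\mathsf{G}^m(\Lri_2))$ stated
there for $\Lri_1\subseteq\Lri_2$ is therefore an equality, and the
common value does not depend on the place. For $\fg=\mathfrak{sl}_2$ we
may take $M=1$. Then $\fa(\fg)$ is the maximal ideal, whose threshold
is $3$, and we recover the known value~$1$.

The theorem does not extend from the position of the rightmost pole to
its order. If $\fg$ is $\mathfrak{sl}_2$ over a quadratic field, viewed
as a Lie algebra over $\Q$, then the pole at $s=1$ is double at split
primes and simple at inert primes.

For a root system $\Phi$ put $\beta_\Phi=\beta(\fg)$, where $\fg$ is the
split semisimple Lie algebra of type $\Phi$ over $\Q$. Recall that a
semisimple group over a $p$-adic field is \emph{unramified} if it is
quasi-split and splits over an unramified extension. The following is a
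local counterpart of the conjecture of Larsen and Lubotzky.

\begin{thmABC}\label{thm:LL}
For every root system $\Phi$ there is a number $p_0$ with the following
property. Let $\mathbf{G}$ be a semisimple group with absolute root
system $\Phi$ over a finite extension $F$ of $\Q_p$, and let $G$ be a
compact open subgroup of $\mathbf{G}(F)$. Then
$\alpha(G)\le\beta_\Phi$. If $\mathbf{G}$ is unramified and $p>p_0$,
then $\alpha(G)=\beta_\Phi$.
\end{thmABC}

Thus all but finitely many Euler factors of an arithmetic group of type
$\Phi$ have abscissa $\beta_\Phi$, whatever the number field and the
form. Also, for every $n$ and all $p$ large in terms of $n$, the group
$\SL_n(\Lri)$ and the unramified unitary group $\SU_n(\Lri)$ have the
same degree of representation growth. For $n=3$ this was read off from
explicit formulae in \cite{AKOV10}, where the resemblance between the
two zeta functions is compared to Ennola duality. The hypothesis on
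$\mathbf{G}$ cannot simply be dropped. The norm-$1$ group of a division
algebra of degree $n$ has abscissa $2/n$, while
$\alpha(\SL_n(\Lri))\ge1/15$; see \cite[Theorems~7.1 and~8.1]{LL}.

\smallskip

Representations of nilpotent groups are counted up to twisting by
one-dimensional characters. Dung and Voll \cite{DV} showed that the
local abscissae of the resulting zeta functions lie in a finite set.

\begin{thmABC}\label{thm:twist}
Let $\mathbf{U}$ be a unipotent group scheme over $\gri$ whose generic
fibre has non-abelian Lie algebra $\fg$. There is a rational number,
depending only on $\C\otimes_k\fg$, which for almost all $F$ is the
abscissa of convergence of the zeta function enumerating twist classes
of irreducible representations of $\mathbf{U}(\Lri)$.
\end{thmABC}

The method also applies to the zeta functions introduced by Grunewald,
Segal and Smith \cite{GSS}. Let $\Lambda\neq0$ be a free $\gri$-module
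of finite rank, equipped either with a bilinear multiplication or with
a set of endomorphisms. Call an $\Lri$-submodule of finite index in
$\Lambda_\Lri=\Lri\otimes_\gri\Lambda$ \emph{admissible} if it is
closed under the multiplication, respectively under the endomorphisms.
Ideals are an instance of the second case. Put
\[
\zeta^{\mathrm{sub}}_{\Lambda_\Lri}(s)
=\sum_{L\text{ admissible}}|\Lambda_\Lri:L|^{-s}.
\]

\begin{thmABC}\label{thm:sub}
There is a rational number, depending only on $\C\otimes_\gri\Lambda$
with its multiplication or its endomorphisms, which for almost all $F$
is the abscissa of convergence of
$\zeta^{\mathrm{sub}}_{\Lambda_\Lri}(s)$.
\end{thmABC}

\begin{corABC}\label{cor:groups}
In each of the following cases the abscissa of convergence takes one
and the same value for almost all primes $p$.
\begin{enumerate}
\item[(a)] The series enumerating the subgroups, or the series
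enumerating the normal subgroups, of $p$-power index in a non-trivial
finitely generated torsion-free nilpotent group. The value depends only
on the complex Lie algebra of the group.
\item[(b)] The series enumerating the open subgroups of the first
principal congruence subgroup of $\mathbf{G}(\Z_p)$, for an algebraic
$\Q$-group $\mathbf{G}\le\GL_n$ of positive dimension. The value
depends only on the complex Lie algebra of $\mathbf{G}$.
\item[(c)] The series enumerating the orders of $p$-power index in a
number field of degree $n\ge2$. The value depends only on $n$.
\end{enumerate}
\end{corABC}

That the local abscissae in Theorem~\ref{thm:sub} lie in a finite set
goes back to du Sautoy and Grunewald \cite{dSG}. The local factors
themselves can involve the number of points on an elliptic curve
\cite{dS}. For the \emph{global} abscissae of nilpotent groups,
dependence on the complex Lie algebra alone is due to Sulca \cite{Su}.

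We do not evaluate the thresholds $\beta_\Phi$, and we give no explicit
bound for the exceptional primes.

\section{Methodology and proofs}\label{sec:method}

The proofs have two steps. First we show that the $p$-adic
integrability of a product of \emph{negative} powers of homogeneous
ideals is independent of the place, with finitely many exceptions. Then
we show that each of our zeta functions has the same abscissa as an
integral of this kind. The usual integral formulae are not of this
kind: they contain positive powers, or have domains cut out by
divisibility conditions. We remove these features by rescaling and by
adding many auxiliary variables.

The link between poles of $p$-adic integrals and log canonical
thresholds is classical; see \cite{VZ}. Singularity theory was brought
to bear on the abscissa of representation growth by Aizenbud and Avni
\cite{AA}. The perturbation in the proof of
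Proposition~\ref{prop:main} is the standard tie-breaking device of
birational geometry. The idea of obtaining geometrically irreducible
varieties from connectedness theorems is taken from Koll\'ar's proof of
a conjecture of Ax \cite{KoAx}, and the untwisted case of the
proposition may be known to specialists.

We write $\pi$ for a uniformiser of $F$, $q$ for the size of the residue
field, and $\mu$ for the Haar measure on $F^m$ with $\mu(\Lri^m)=1$. The
absolute value is normalised by $|\pi|=q^{-1}$.

\subsection{Connectedness and $p$-adic integrability}

For a homogeneous ideal $\fa$ in a polynomial ring, let $\|\fa(y)\|$ be
the maximum of the absolute values at $y$ of a fixed finite set of
homogeneous generators. On bounded sets, another choice of generators
changes this function by a bounded factor. For sums and products of
ideals we use the obvious generators, so that
$\|\fa+\fb\|=\max\{\|\fa\|,\|\fb\|\}$ and $\|\fa\fb\|=\|\fa\|\,\|\fb\|$.

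Let $\fa_1,\dots,\fa_r$ be non-zero homogeneous ideals on the affine
space $V=\mathbb{A}^m_k$, all stable under a finite group
$\Theta\le\GL_m(k)$. The group $\Theta$ is needed only for
Theorem~\ref{thm:LL}; elsewhere it is trivial. For $\theta\in\Theta$ let
$V^\theta$ be the twist of $V_F$ by the unramified cocycle which sends
the Frobenius element to $\theta$. It is again a vector space over $F$,
and the $\fa_i$ descend to it. For
$\mathbf{c}=(c_1,\dots,c_r)\in\Q_{\ge0}^r$ put
\[
f_{\mathbf{c}}(y)=\prod_{i=1}^r\|\fa_i(y)\|^{-c_i}.
\]
By homogeneity, $f_{\mathbf{c}}(\pi y)/f_{\mathbf{c}}(y)$ lies between
two positive constants. Hence $f_{\mathbf{c}}$ is locally integrable on
$V^\theta(F)$ as soon as it is integrable near $0$.

Apply functorial principalisation \cite[Theorem~3.35]{KoRes} to the
product of the $\fa_i$. This gives a morphism $h\colon Y\to V$ over $k$
which is a composite of blow-ups in smooth $\Theta$-stable centres,
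possibly of codimension one. The strict transform in $Y$ of the
exceptional divisor of each single blow-up is smooth and
$\Theta$-stable. Together these divisors have simple normal crossings,
and each $\fa_i\mathcal{O}_Y$ is the ideal of a divisor supported on
them. Group their geometric components into orbits under
$\Theta\times\Gal(\bar k/k)$, and let $E_j$, $j\in J$, be the unions of
the individual orbits. Each $E_j$ is defined over $k$, is
$\Theta$-stable, and is smooth, so its geometric components are pairwise
disjoint. Write
\[
\fa_i\mathcal{O}_Y=\mathcal{O}_Y\Bigl(-\sum_jN_{ij}E_j\Bigr),\qquad
K_Y=h^*K_V+\sum_j(\nu_j-1)E_j,
\]
and put $N_j=\sum_ic_iN_{ij}$. We say that $\mathbf{c}$ is \emph{klt}
(Kawamata log terminal) if
\begin{equation}\label{eq:klt}
N_j<\nu_j\quad\text{for all $j$ with }E_j\cap h^{-1}(0)\ne\varnothing .
\end{equation}
This condition is independent of the resolution and is unaffected by
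extension of the ground field. For $r=1$ it says that $c_1<\lct(\fa_1)$.

We use the following theorem of Shokurov and Koll\'ar; see
\cite[Theorem~5.48]{KM}.

\begin{conn}
Let $h\colon Y\to X$ be a proper birational morphism of complex
varieties, with $Y$ smooth and $X$ normal. Let $D$ be a $\Q$-divisor on
$Y$ with simple normal crossings support, such that $h_*D$ is effective
and $-(K_Y+D)$ is $h$-nef. Then the union of the components of $D$ with
coefficient at least $1$ is connected in a neighbourhood of every fibre
of $h$.
\end{conn}

\begin{prop}\label{prop:main}
Let $\mathbf{c}\in\Q_{\ge0}^r$.
\begin{enumerate}
\item[(a)] If $\mathbf{c}$ is klt, then $f_{\mathbf{c}}$ is locally
integrable on $V^\theta(F)$ for all $F$ and all $\theta\in\Theta$.
\item[(b)] If $\mathbf{c}$ is not klt, then for almost all $F$ and all
$\theta\in\Theta$ the function $f_{\mathbf{c}}$ is not locally
integrable on $V^\theta(F)$.
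\end{enumerate}
\end{prop}

\begin{proof}
The variety $Y$ is quasi-projective, so $h$ can be twisted to a
resolution $Y^\theta\to V^\theta$ over $F$. Consider an $F$-point of
$Y^\theta$. The geometric components of the $E_j$ through it are
permuted by $\Gal(\bar F/F)$. An orbit corresponds to a finite extension
$F_l$ of $F$ and to a local equation $u_l$ with values in $F_l$, and the
$u_l$ are part of an $F$-analytic chart with values in
$\prod_lF_l\times F^{m'}$. In this chart the pull-back of
$f_{\mathbf{c}}\,d\mu$ has density comparable to
\begin{equation}\label{eq:chart}
\prod_l|u_l|_{F_l}^{\,\nu_{j(l)}-1-N_{j(l)}},
\end{equation}
where $|\cdot|_{F_l}$ is the normalised absolute value of $F_l$ and
$E_{j(l)}$ contains the $l$-th orbit. If \eqref{eq:klt} holds, this is
integrable near every $F$-point of the fibre over $0$. Since $h$ is
proper, (a) follows.

For (b), let $X$ be the complement in $V$ of the images of those $E_j$
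which miss $h^{-1}(0)$. Replace $Y$ by $h^{-1}(X)$ and discard the
corresponding indices. Now every $E_j$ meets $h^{-1}(0)$, and by
assumption
\[
\tau=\min\{\nu_j/N_j\mid N_j>0\}\le1 .
\]
\emph{We claim that this minimum is attained by a geometrically
irreducible $E_j$.}

As $h$ is a composite of blow-ups in $\Theta$-stable centres, some
divisor $-\sum_j\delta_jE_j$ with rational $\delta_j\ge0$ is $h$-ample.
Relative ampleness survives scaling and small perturbations. So we may
assume that $0<\delta_j<1$ for all $j$, and that the numbers
$(\nu_j-\delta_j)/N_j$ with $N_j>0$ are pairwise distinct. Let
$\tau'>0$ be the least of them, attained at $j=j_0$. By taking the
$\delta_j$ small we also ensure that $\nu_{j_0}/N_{j_0}=\tau$. Set
\[
D=\sum_j(\tau'N_j+\delta_j-\nu_j+1)E_j .
\]
The coefficient of $E_{j_0}$ is $1$ and all other coefficients are less
than $1$. If $E_j$ is not contracted by $h$, then $\nu_j=1$ and its
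coefficient is positive; thus $h_*D$ is effective. Furthermore,
\[
-(K_Y+D)=-h^*K_X+\tau'\sum_ic_i\Bigl(-\sum_jN_{ij}E_j\Bigr)
-\sum_j\delta_jE_j .
\]
Each divisor in brackets is $h$-nef, because $\fa_i\mathcal{O}_Y$ is
generated by global sections. Since all $c_i\ge0$, the divisor
$-(K_Y+D)$ is $h$-ample. By the Connectedness Theorem, $E_{j_0}$ is
geometrically connected near $h^{-1}(0)$.

The geometric components of $E_{j_0}$ are disjoint and are permuted
transitively by $\Theta\times\Gal(\bar k/k)$. This group fixes the point
$0$, so every component meets $h^{-1}(0)$. Hence there is only one
component, and the claim is proved.

Choose a non-empty affine $\Theta$-stable open subset
$U\subseteq E_{j_0}$ which meets no other $E_j$, and embed it
equivariantly as a closed subvariety of a linear representation of
$\Theta$. Outside a finite set of places, these data have a smooth model
with geometrically irreducible fibres. Since the cocycle is unramified,
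$U^\theta$ has a smooth model over $\Lri$. Its special fibre is a
geometrically irreducible subvariety of an affine space over
$\mathbb{F}_q$, with dimension, degree and ambient dimension bounded
independently of $F$ and $\theta$. By the Lang--Weil estimate \cite{LW},
this fibre has a rational point once $q$ exceeds a constant, and
excluding finitely many further places guarantees this. Hensel's lemma
gives a point of $U^\theta(F)$. Near it the density \eqref{eq:chart} is
$|u|^{\nu_{j_0}-1-N_{j_0}}$, which is not integrable because
$N_{j_0}\ge\nu_{j_0}$.
\end{proof}

The proof of (a) uses only a resolution over $F$. It therefore applies
equally to ideals which are defined over $F$ but not over $k$.

\begin{lem}\label{lem:abscissa}
Let $s_0$ be a positive integer, and let $\mathbf{c}(s)$ be a tuple of
affine functions with rational coefficients which are non-negative on
$[0,s_0]$. Suppose that for all $F$, or for almost all $F$, we are given
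a number $\alpha_F\in[0,s_0)$ such that, for $0<s\le s_0$, the integral
\[
I_F(s)=\int_{\Lri^m}f_{\mathbf{c}(s)}\,d\mu
\]
is finite when $s>\alpha_F$ and infinite when $s<\alpha_F$. Then
\[
\beta=\inf\{s\in[0,s_0]\cap\Q\mid\mathbf{c}(s)\text{ is klt}\}
\]
is rational, $\alpha_F\le\beta$ whenever $\alpha_F$ is given, and
$\alpha_F=\beta$ for almost all $F$.
\end{lem}

\begin{proof}
Since $I_F(s_0)$ is finite, $\mathbf{c}(s_0)$ is klt by
Proposition~\ref{prop:main}(b). Condition \eqref{eq:klt} consists of
finitely many strict linear inequalities in $s$ with rational
coefficients. Hence $\beta$ is rational, $\mathbf{c}(s)$ is klt for all
rational $s\in(\beta,s_0]$, and $\mathbf{c}(\beta)$ is not klt if
$\beta>0$. Part (a) of the proposition gives $\alpha_F\le\beta$, which
settles the case $\beta=0$. If $\beta>0$, part (b) gives
$I_F(\beta)=\infty$, and so $\alpha_F\ge\beta$, for almost all $F$.
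\end{proof}

\subsection{Co-adjoint orbits and Pfaffian ideals}\label{sec:perfect}

We use the Kirillov orbit method in the following form; see \cite{Go}
and \cite[Section~2]{AKOV13}, and compare \cite{Ja}. If $H$ is a potent
saturable pro-$p$ group whose Lie lattice $\fh$ spans a perfect Lie
algebra, then
\begin{equation}\label{eq:orbit}
\zeta_H(s)=\sum_{\chi\in\widehat{\fh}}|\fh:\Rad(\chi)|^{-(s+2)/2}.
\end{equation}
Here $\widehat{\fh}$ is the Pontryagin dual of $\fh$ and
$\Rad(\chi)=\{x\in\fh\mid\chi([x,\fh])=1\}$.

\begin{proof}[Proof of Theorem~\ref{thm:perfect}]
Fix a basis $e_1,\dots,e_d$ of $\fg$, and let
$\mathcal{R}(\omega)=(\omega([e_i,e_j]))_{i,j}$ for $\omega\in F^d$. For
large $l$, the lattice $\fh=\pi^l\bigoplus_i\Lri e_i$ corresponds to an
open subgroup $H$ of $G$ to which \eqref{eq:orbit} applies, and
$\alpha(G)=\alpha(H)$. An additive character of $F$ with conductor
$\Lri$ identifies $\widehat{\fh}$ with $(F/\Lri)^d$. The radical of the
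class of $\omega$ then becomes
$\{x\in\Lri^d\mid x\mathcal{R}(\pi^l\omega)\in\Lri^d\}$.

Let $P(\omega)$ be the maximum of $1$ and the absolute values of all
principal Pfaffians of $\mathcal{R}(\omega)$. An alternating matrix is
congruent under $\GL_d(\Lri)$ to a block diagonal matrix with blocks of
size at most $2$. This shows that the radical has index
$P(\pi^l\omega)^2$. Therefore
\[
\zeta_H(s)=q^{dl}\int_{F^d}P(\omega)^{-s-2}\,d\mu(\omega).
\]
As $\fg$ is perfect, the entries of $\mathcal{R}$ span the space of
linear forms. We may thus take the coordinates as generators of
$\fp_1$, and replace $P$ by $\max\{1,\|\fp_1\|,\|\fp_2\|,\dots\}$, which
differs from it by a bounded factor. Now $P(\omega)\ge\|\omega\|$,
whence $0\le\alpha(G)\le d-2$.

Let $0\le s\le d-1$. Summing a geometric series, we see that
$\zeta_H(s)$ converges if and only if
\begin{equation}\label{eq:layers}
\sum_{n\ge0}q^{-n(s+2)}\,\mu\{\omega\mid P(\omega)\le q^n\}
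\end{equation}
does. In the $n$-th term substitute $\omega=\pi^{-2n}y$. The generators
of $\fp_j$ have degree $j$, so the condition $P(\omega)\le q^n$ becomes
\[
\|\fp_j(y)\|\le q^{-n(2j-1)}\ \text{ for all }j\ge1,
\qquad\text{that is,}\qquad\|\fa(y)\|\le q^{-nM},
\]
where $\fa=\fa(\fg)$. Thus \eqref{eq:layers} equals
\[
\sum_{n\ge0}q^{n(2d-2-s)}\,\mu\{y\mid\|\fa(y)\|\le q^{-nM}\}.
\]
The set $\{\|\fa\|\le1\}$ is a bounded neighbourhood of $0$, and
$2d-2-s>0$. We conclude that, for $0\le s\le d-1$,
\begin{equation}\label{eq:criterion}
\zeta_H(s)<\infty\iff
\|\fa\|^{-(2d-2-s)/M}\text{ is locally integrable on }F^d .
\end{equation}
The exponent $c(s)=(2d-2-s)/M$ is klt precisely when $s>\beta(\fg)$. The
infinite group $H$ has infinitely many irreducible representations, so
$\zeta_H(0)=\infty$. By Proposition~\ref{prop:main}(a), $c(0)$ is not
klt, that is, $\beta(\fg)\ge0$. The theorem now follows from
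Lemma~\ref{lem:abscissa} with $s_0=d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LL}]
The derivation of \eqref{eq:criterion} is valid for every perfect Lie
algebra over $F$. Let $\fg$ be split of type $\Phi$ over $\Q$; by
Theorem~\ref{thm:perfect} and its proof, $0\le\beta_\Phi\le d-2$. The
Lie algebra of $\mathbf{G}$ becomes isomorphic to $\fg$ over $\bar F$,
so its ideal \eqref{eq:beta} has the same log canonical threshold as
$\fa(\fg)$. Proposition~\ref{prop:main}(a), applied over $F$, gives
$\alpha(G)\le\beta_\Phi$.

Let $\Theta$ be the finite group of automorphisms of $\fg$ which
preserve a pinning. It acts linearly on $\fg^*$ and preserves
$\fa(\fg)$. If $\mathbf{G}$ is unramified, its Lie algebra is the twist
of $F\otimes\fg$ by the unramified cocycle attached to some
$\theta\in\Theta$. The exponent $c(\beta_\Phi)$ is not klt. By
Proposition~\ref{prop:main}(b) and \eqref{eq:criterion}, there is a
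number $p_0$, depending only on $\Phi$, such that
$\zeta_H(\beta_\Phi)=\infty$ whenever $p>p_0$. Hence
$\alpha(G)\ge\beta_\Phi$ for these $p$.
\end{proof}

\subsection{Twist classes and auxiliary variables}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
For almost all $F$ the group $\mathbf{U}(\Lri)$ corresponds to a Lie
lattice $\fh$, and its twist zeta function is
\[
\sum_{\chi\in\widehat{[\fh,\fh]}}
|\fh:\Rad(\chi)|^{-s/2}\,|\fh:\fh_\chi|^{-1},\qquad
\fh_\chi=\{x\in\fh\mid\chi([x,[\fh,\fh]])=1\};
\]
see \cite[Section~2]{SV} and \cite[Section~3.4]{Vo}. Choose a basis of
$\fg$ whose last $e\ge1$ members span $[\fg,\fg]$. For almost all $F$ it
is a basis of $\fh$ whose last $e$ members span $[\fh,\fh]$. The
$d\times d$ matrix $\mathcal{R}(\omega)$ now depends on $\omega\in F^e$,
and we regard the $\fp_j$ as ideals in $e$ variables. Let $\fq_j$ be
generated by the $j\times j$ minors of the last $e$ columns of
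$\mathcal{R}$, with $\fq_0=(1)$. Put $Q=\max_j\|\fq_j\|$, and define $P$
as in Section~\ref{sec:perfect}. By the theory of elementary divisors,
the zeta function equals
\begin{equation}\label{eq:twist}
\int_{F^e}P(\omega)^{-s}Q(\omega)^{-1}\,d\mu(\omega).
\end{equation}
The entries of $\mathcal{R}$ span the linear forms in $e$ variables, so
we may again assume that $P(\omega)\ge\|\omega\|$. There are infinitely
many twist classes, and hence the abscissa $\alpha_F$ lies in $[0,e]$.

For $s>0$ consider
\[
K(s)=\sum_{n\ge0}\ \int_{\|\omega\|\le q^{2n}}
\max\{P(\omega),q^n\}^{-s}\,Q(\omega)^{-1}\,d\mu(\omega).
\]
Fix $\omega$ and write $P(\omega)=q^t$. The index $n=t$ occurs in the
sum for this $\omega$. So the sum of $\max\{P(\omega),q^n\}^{-s}$ over
the indices which occur lies between $P(\omega)^{-s}$ and
$\bigl(t+(1-q^{-s})^{-1}\bigr)P(\omega)^{-s}$. It follows that $K(s)$ is
finite for $s>\alpha_F$ and infinite for $0<s<\alpha_F$.

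Substitute $\omega=\pi^{-2n}y$ with $y\in\Lri^e$. Introduce new
variables $z_1,\dots,z_N$, generating an ideal $\fz$. The set of
$z\in\Lri^N$ with $\|z\|=q^{-n}$ has measure $(1-q^{-N})q^{-nN}$, and on
this set
\[
\max\{P(\omega),q^n\}=\|\fz\|^{-2d}\|\fa\|,\qquad
Q(\omega)=\|\fz\|^{-2d}\|\fb\|,
\]
where $\fa$ and $\fb$ are the homogeneous ideals
\[
\fa=\fz^{2d-1}+\sum_{1\le j\le d/2}\fz^{2d-2j}\fp_j,\qquad
\fb=\sum_{0\le j\le e}\fz^{2d-2j}\fq_j
\]
of $k[z,y]$. Consequently
\[
(1-q^{-N})K(s)=\int_{\Lri^{N+e}}
\|\fz\|^{-(N+2e-2d(s+1))}\,\|\fa\|^{-s}\,\|\fb\|^{-1}\,d\mu .
\]
With $s_0=e+1$ and $N=2d(e+2)$ the hypotheses of
Lemma~\ref{lem:abscissa} hold. Thus $\alpha_F$ has one rational value
for almost all $F$.

Two Lie algebras over number fields which are isomorphic over $\C$ are
isomorphic over some common number field $k'$. For every $F$ containing
$k'$, the two integrals \eqref{eq:twist} then have the same abscissa, as
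a change of basis alters $P$ and $Q$ by bounded factors. So the two
values agree.
\end{proof}

\subsection{Subobjects and random generators}

The standard integral for $\zeta^{\mathrm{sub}}$ parametrises a lattice
by a triangular basis. We use a long list of generators instead, and we
replace the closure conditions by a penalty.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Identify $\Lambda_\Lri$ with $\Lri^d$, and abbreviate
$\zeta=\zeta^{\mathrm{sub}}_{\Lambda_\Lri}$. The series enumerating all
lattices in $\Lri^d$ is $\xi(s)=\prod_{i=0}^{d-1}(1-q^{i-s})^{-1}$, and
every $\pi^n\Lri^d$ is admissible. So the abscissa $\alpha_F$ of $\zeta$
lies in $[0,d-1]$.

For any lattice $L\subseteq\Lri^d$ of finite index, put $L^+=L+L\cdot L$
in the case of a multiplication. In the case of endomorphisms, let $L^+$
be the smallest admissible lattice containing $L$. In both cases $L$ is
admissible if and only if $L^+=L$. Let $B=d^2+1$ and
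\[
Z(s)=\sum_L|\Lri^d:L|^{-s}\,|L^+:L|^{-B},
\]
the sum extending over all lattices of finite index.

We claim that, for $0\le s\le d$, the series $Z(s)$ and $\zeta(s)$
converge together. Clearly $\zeta(s)\le Z(s)$. In the case of
endomorphisms, grouping the terms according to $L^+$ gives
$Z(s)\le\xi(s+B)\zeta(s)$. In the case of a multiplication, suppose that
$|L^+:L|=q^n$. Then $\pi^nL^+\subseteq L$, and hence
\[
(\pi^nL)\cdot(\pi^nL)\subseteq\pi^{2n}L^+\subseteq\pi^nL .
\]
So $\pi^nL$ is admissible, of index $q^{nd}|\Lri^d:L|$. As $L$ is
determined by $n$ and $\pi^nL$, we obtain
$Z(s)\le\sum_{n\ge0}q^{n(ds-B)}\zeta(s)$. Since $ds<B$, the claim
follows.

Let $N=B+d$. For $y\in\Mat_{N\times d}(\Lri)$ let $L(y)$ be the row span
of $y$; it has finite index outside a set of measure zero. For a given
lattice $L$,
\[
\mu\{y\mid L(y)=L\}=\gamma\,|\Lri^d:L|^{-N},\qquad
\gamma=\prod_{i=0}^{d-1}(1-q^{i-N}),
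\]
because the $N$ rows must lie in $L$ and span $L/\pi L$. Moreover
$|\Lri^d:L(y)|=\|\fd(y)\|^{-1}$, where $\fd$ is the ideal of $d\times d$
minors of $y$.

The lattice $L(y)^+$ is the row span of a larger matrix. Its rows are
the rows of $y$ together with their pairwise products, respectively
their images under a fixed finite set which spans the $\gri$-algebra
generated by the endomorphisms. Each of these rows consists of
homogeneous polynomials in $y$ of a single degree, with coefficients in
$\gri$. So the $d\times d$ minors of the larger matrix generate a
homogeneous ideal $\fb$, and $|\Lri^d:L(y)^+|=\|\fb(y)\|^{-1}$.
Therefore
\[
\gamma\,Z(s)=\int_{\Mat_{N\times d}(\Lri)}
\|\fd\|^{s+B-N}\,\|\fb\|^{-B}\,d\mu
=\int_{\Mat_{N\times d}(\Lri)}\|\fd\|^{-(d-s)}\,\|\fb\|^{-B}\,d\mu .
\]
By Lemma~\ref{lem:abscissa} with $s_0=d$, the abscissa $\alpha_F$ has
one rational value for almost all $F$.

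Finally, two structures which are isomorphic over $\C$ are isomorphic
over a ring of $S$-integers in some number field $k'$. Their zeta
functions then coincide for almost all $F$ containing $k'$, so the two
values agree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
(a) By \cite[Theorem~4.1]{GSS}, the rational Lie algebra of the group
contains a full Lie ring whose subrings and ideals of $p$-power index
are enumerated, for almost all $p$, by the same two series. Apply
Theorem~\ref{thm:sub}.

(b) Let $\Lambda$ be the intersection of the Lie algebra of $\mathbf{G}$
with $\Mat_{n\times n}(\Z)$. For almost all $p$, the congruence subgroup
is a uniform pro-$p$ group of dimension less than $p$, with Lie lattice
$p\Lambda_{\Z_p}$. Its open subgroups then correspond to the open Lie
sublattices, with indices preserved \cite{Kl,GSK}. Every Lie sublattice
of $p\Lambda_{\Z_p}$ is one of $\Lambda_{\Z_p}$, and $L\mapsto pL$ is an
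injection in the other direction. Both maps change indices by a bounded
factor. So the two Lie lattices have the same abscissa, and
Theorem~\ref{thm:sub} applies.

(c) Let $R$ be the ring of integers of the field. Write
$R=\Z\cdot1\oplus\Lambda$, and multiply elements of $\Lambda$ by
projecting their product in $R$ back to $\Lambda$. The unital
$\Lri$-subalgebras of finite index in $\Lri\otimes R$ are exactly the
modules $\Lri\cdot1\oplus L$ with $L$ admissible. By
Theorem~\ref{thm:sub}, the series enumerating them has one abscissa for
almost all $F$. The same holds with $\Z^n$ in place of $R$. Over every
prime which is unramified in $R$ there is an $F$ with
$\Lri\otimes R\cong\Lri^n$, so the two abscissae are equal.
\end{proof}

\end{document}
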